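\documentclass[11pt,reqno]{amsart}

\usepackage{amsmath}
\usepackage{amssymb}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Example}[Theorem]{Example}

\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\vp}{\varphi}
\newcommand{\des}{\mathrm{des}}
\DeclareMathOperator*{\Res}{Res}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Time-band limiting on simplices]{Ruijsenaars-Schneider equilibria and
the exact solution of time-band limiting on simplices}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We diagonalize, in every dimension $d$, the time-band limiting operator
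attached to a lattice simplex in $\Z^d$ and a matching simplex in the dual
torus. The eigenfunctions are indexed by partitions, and each is given
explicitly in terms of a real equilibrium of a rational Ruijsenaars-Schneider
system in an external field. Each eigenvalue is a single residue of an
elementary function, and it factors into $d$ Fermi-Dirac terms. We deduce which
eigenfunctions are concentrated, and a limit law for individual eigenvalues in
the plunge region. The eigenvalue formula and the asymptotics extend to the
Fourier transform on $\R^d$. For $d=1$ we obtain exact formulas for the
eigenvalues of Slepian's prolate matrix and of the sine kernel.
\end{abstract}

\maketitle

\section{Introduction}

In \cite{SP,LP}, Slepian, Pollak and Landau determined how much of the energy of
a band-limited function can lie in a given interval. The answer is encoded in
the spectrum of an integral operator, which they could analyze because it
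commutes with a second-order differential operator. Slepian found the same
phenomenon for a pair of balls \cite{S4} and for Fourier series \cite{S5}. The
need for other geometries, notably in tomography \cite{Gr}, led Duistermaat and
Gr\"unbaum \cite{DG} to the bispectral problem.

That problem turned out to be governed by integrable particle systems. Wilson
\cite{W} identified its rank one solutions with the points of the Calogero-Moser
spaces. For a discrete variable, Haine and Iliev \cite{HI} constructed rank one
solutions from polynomial $\tau$-functions of the discrete KP hierarchy, and
Iliev \cite{I} proved that the zeros of these polynomials are rational
Ruijsenaars-Schneider particles \cite{RS}. Casper and Yakimov \cite{CY} later
used bispectral functions to produce large families of integral operators in one
variable that commute with differential operators.

The original question, for the ordinary Fourier transform in several variables,
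is much less developed. Boxes and balls reduce to one variable. For other pairs
of regions, the available results describe the counting function of the
eigenvalues: see Sobolev's proof of Widom's conjecture \cite{So} and the recent
uniform estimates of Kulikov and Dam Larsen \cite{KL}. They do not identify the
eigenfunctions or give formulas for the eigenvalues. Even in one variable, the
commuting operator supplies the eigenfunctions, and the eigenvalues of the
limiting operator have to be extracted from them afterwards.

In the present paper we show that Ruijsenaars-Schneider particles solve the
limiting problem itself, for a pair of simplices in any dimension. We consider
trigonometric polynomials with frequencies in
$$\{n\in\Z^d:\ n_j\geq 0,\ n_1+\dots+n_d\leq M\}$$
and measure their energy in the region $0<\theta_1<\dots<\theta_d<\vp$. To each
partition $\mu$ in an $M\times d$ rectangle we attach a real equilibrium
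$v_1<\dots<v_M$, which is the minimum of an explicit convex function. We prove
that the complete list of eigenvalues is
$$\lambda_\mu=\frac{1}{(2\pi)^d}\,\Res_{t=0}\ \frac{e^{\vp t}}{t^{d+1}}
\prod_{k=1}^M\frac{v_k^2+\frac14}{(t-v_k)^2+\frac14},$$
and we write down the eigenfunctions. We then show that a single integer
$\nu(\mu)$ decides whether $\lambda_\mu$ is close to $1$ or to $0$, and we find
the profile of the transition. To our knowledge, this is the first complete
solution of the problem for regions that are neither products nor rotationally
symmetric in suitable coordinates, and the formula for $\lambda_\mu$ is new also
for $d=1$.

The closest earlier work is that of Bernard, Cramp\'e and Vinet \cite{BCV} on the
finite Fourier transform in one variable. They diagonalize the commuting
tridiagonal matrix by a Bethe ansatz and express the limiting operator as a
polynomial in that matrix. Our main tool is a twisted form of Derkachov's
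$Q$-operator for the noncompact Heisenberg chain \cite{De}. It is also the
transition matrix of a zero-range process of the kind solved by Povolotsky
\cite{Po}. What we add is that it commutes with the limiting operator, and the
computation and analysis of the eigenvalues of the latter. For a classical
relative, linking Lagrangian products involving a simplex to the Toda lattice,
see Ostrover, Ramos and Sepe \cite{ORS}.

Section \ref{se2} introduces the operator and the equilibria. The results are
stated in Section \ref{se3} and proved in Sections \ref{se4}--\ref{se6}.

\section{The limiting operator and the Bethe equations}\label{se2}

We fix integers $d,M\geq1$ and a number $0<\vp<2\pi$, and we put
$$L=d+1,\qquad K=\frac{M\vp}{2\pi}.$$
Let $\cP$ be the space of homogeneous polynomials of degree $M$ in
$z_0,\dots,z_d$, with the inner product in which the monomials are orthonormal.
Setting $z_0=1$ and $z_j=e^{i\theta_j}$ identifies $\cP$ with the space of
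trigonometric polynomials from the introduction. The \emph{time-band limiting
operator} $T=T(\vp)$ on $\cP$ is defined by
\begin{equation}\label{2.1}
\langle TF,G\rangle=\frac{1}{(2\pi)^d}\int_{0<\theta_1<\dots<\theta_d<\vp}
F(\theta)\overline{G(\theta)}\,d\theta .
\end{equation}
For $d=1$ it is unitarily equivalent to the prolate matrix of \cite{S5}, with
entries $\sin(\vp(n-n')/2)/(\pi(n-n'))$ for $0\leq n,n'\leq M$.

Throughout, $\mu$ denotes a partition $d\geq\mu_1\geq\dots\geq\mu_M\geq0$. There
are $\binom{M+d}{d}=\dim\cP$ such partitions. We write $|\mu|=\sum_k\mu_k$ and
$\mu_j'=\#\{k:\mu_k\geq j\}$. For real $v$ let
$$p(v)=2\arg(v+i/2)=\pi-2\arctan 2v\in(0,2\pi).$$

\begin{Lemma}\label{le2.1}
For every $\mu$ there is a unique real solution $v_1<\dots<v_M$ of
\begin{equation}\label{2.2}
L\,p(v_k)+2\sum_{l\neq k}\arctan\frac{1}{v_k-v_l}=\vp+2\pi\mu_k,
\qquad k=1,\dots,M.
\end{equation}
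\end{Lemma}

\begin{proof}
We use the convexity argument of Yang and Yang \cite{YY}. For increasing $v$, the
system is equivalent to
\begin{equation}\label{2.3}
2L\arctan2v_k+2\sum_{l}\arctan(v_k-v_l)=c_k,
\end{equation}
where $c_k=\pi(L+2k-M-1)-\vp-2\pi\mu_k$. The $c_k$ increase strictly, and the
left-hand sides are the values of one increasing function at the points $v_k$.
Hence every real solution of \eqref{2.3} is increasing. These solutions are the
critical points of the strictly convex function
$$S(v)=2L\sum_k\int_0^{v_k}\arctan2x\,dx
+2\sum_{k>l}\int_0^{v_k-v_l}\arctan x\,dx-\sum_kc_kv_k .$$
Since $\sum_k(2k-M-1)v_k=\sum_{k>l}(v_k-v_l)$ and $0<\vp+2\pi\mu_k<2\pi L$, we
have
$$\lim_{r\to+\infty}\frac{S(rv)}{r}\geq
\sum_k\big(\pi L-|\pi L-\vp-2\pi\mu_k|\big)|v_k|>0\qquad\text{for }v\neq0 .$$
Thus $S$ has exactly one critical point.
\end{proof}

Clearly the solution determines $\mu$. Exponentiating \eqref{2.2} gives the Bethe
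equations
\begin{equation}\label{2.4}
V_k^+=V_k^-,\qquad\text{where}\quad
V_k^\pm=e^{\mp i\vp/2}\Big(v_k\pm\frac i2\Big)^L
\prod_{l\neq k}\frac{v_k-v_l\pm i}{v_k-v_l}.
\end{equation}
Put $Q(z)=\prod_k(z-v_k)$. Then \eqref{2.4} says that there is a real polynomial
$\Lambda$ of degree at most $L$ satisfying Baxter's equation
\begin{equation}\label{2.5}
\Lambda(z)Q(z)=e^{-i\vp/2}\Big(z+\frac i2\Big)^LQ(z+i)
+e^{i\vp/2}\Big(z-\frac i2\Big)^LQ(z-i).
\end{equation}

\begin{Remark}\label{re2.2}
With $x_k=-iv_k$, the product in $V_k^+$ is the one in the Ruijsenaars-Schneider
Lax matrix of \cite{I}. Equations \eqref{2.4} hold exactly when $(v,y)=(v,0)$ is
an equilibrium of the Ruijsenaars-Schneider Hamiltonian with external field
$$\sum_{k}\big(V_k^+(e^{y_k}-1)+V_k^-(e^{-y_k}-1)\big).$$
For the relation between such equilibria and Bethe equations see van Diejen
\cite{vD}.
\end{Remark}

Let
$$w_k=iv_k-\frac12,\qquad \xi_k=\frac{w_k+1}{w_k}=e^{-ip(v_k)},\qquad
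\zeta_{kl}=1-\frac{1}{w_k-w_l}.$$
For $x\in\Z^M$ we define the Bethe wave function
\begin{equation}\label{2.6}
\psi(x)=\sum_{\sigma\in S_M}\ \prod_{k<l}\zeta_{\sigma(k)\sigma(l)}\
\prod_{k}\xi_{\sigma(k)}^{x_k}.
\end{equation}
Equations \eqref{2.4} can be written as
$\xi_k^L\prod_{l\neq k}\zeta_{lk}/\zeta_{kl}=e^{-i\vp}$. Therefore
\begin{equation}\label{2.7}
\psi(x_2,\dots,x_M,x_1+L)=e^{-i\vp}\psi(x_1,\dots,x_M).
\end{equation}
Finally, we set
\begin{equation}\label{2.8}
F_\mu(z)=\sum_{0\leq x_1\leq\dots\leq x_M\leq d}\psi(x)\,
z_{x_1}z_{x_2}\cdots z_{x_M},\qquad
R_\mu(t)=\prod_{k=1}^M\frac{v_k^2+\frac14}{(t-v_k)^2+\frac14}.
\end{equation}

\section{The eigenvalues and their transition}\label{se3}

Our principal result describes the spectral decomposition of $T$.

\begin{Theorem}\label{th3.1}
The polynomials $F_\mu$ form an orthogonal basis of $\cP$, and
$TF_\mu=\lambda_\mu F_\mu$ with
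\begin{equation}\label{3.1}
\lambda_\mu=\frac{1}{(2\pi)^d}\,\Res_{t=0}\ \frac{e^{\vp t}R_\mu(t)}{t^{d+1}} .
\end{equation}
\end{Theorem}

\begin{Example}\label{ex3.2}
For $d=1$ we find that the eigenvalues of the prolate matrix are
$$\lambda_\mu=\frac{\vp}{2\pi}+\frac1\pi\sum_{k=1}^M\frac{v_k}{v_k^2+\frac14}.$$
In general, $(2\pi)^d\lambda_\mu$ is the elementary Schur polynomial of degree
$d$, a polynomial $\tau$-function of the KP hierarchy, evaluated at the times
$$t_n=\vp\,\delta_{n,1}+\frac2n\Re\sum_k\Big(v_k+\frac i2\Big)^{-n}.$$
For two triangles this reads $\lambda_\mu=(t_1^2+2t_2)/(8\pi^2)$.
\end{Example}

The next theorem says where the rest of the energy goes. For
$\theta\in[0,2\pi)^d$, let $\des(\theta)\in\{0,\dots,d\}$ be the number of
descents of the sequence $(0,\theta_1,\dots,\theta_d,\vp)$. Up to a null set, the
region in \eqref{2.1} is $\{\des=0\}$. Define
$$P_\mu(y)=\frac{\int y^{\des(\theta)}|F_\mu(\theta)|^2\,d\theta}
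{\int|F_\mu(\theta)|^2\,d\theta},$$
with both integrals taken over $[0,2\pi)^d$.

\begin{Theorem}\label{th3.3}
There are real numbers $\delta_1>\dots>\delta_d$, different from the $v_k$, such
that exactly $\mu_j'$ of the $v_k$ lie to the left of $\delta_j$, and
\begin{equation}\label{3.2}
P_\mu(y)=\prod_{j=1}^d\frac{1+ye^{2\pi\delta_j}}{1+e^{2\pi\delta_j}}.
\qquad\text{In particular,}\quad
\lambda_\mu=\prod_{j=1}^d\frac{1}{1+e^{2\pi\delta_j}} .
\end{equation}
\end{Theorem}

We define the \emph{level} of $\mu$ by
$$\nu(\mu)=\sum_{k:\ \mu_k>0}(L-\mu_k)=L\mu_1'-|\mu| .$$
For large $K$ there are asymptotically $K^d/(d!)^2$ partitions of level at most
$K$, which is also the leading term of the trace of $T$. These are the partitions
that index the concentrated eigenfunctions.

\begin{Theorem}\label{th3.4}
Write $\nu=\nu(\mu)$.
\begin{itemize}
\item[(i)] There are constants $c,C>0$, depending only on $d$, such that for all
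$M$, $\vp$ and $\mu$ the quantity
$$C\exp\Big(-\frac{c\,|\nu-K|}{\log(K+\nu+2)}\Big)$$
is an upper bound for $1-\lambda_\mu$ if $\nu\leq K$, and for $\lambda_\mu$ if
$\nu\geq K$.
\item[(ii)] Let $M,\vp,\mu$ vary so that $K\to\infty$, $\vp$ stays away from
$2\pi$, and $(\nu-K)/\log K\to b\in\R$. If $d\geq2$, assume also that the number
of parts of $\mu$ equal to $1$ is $K^{1-o(1)}$. Then
\begin{equation}\label{3.3}
\lambda_\mu\longrightarrow\Big(1+\exp\frac{2\pi^2b}{d(d+1)}\Big)^{-1}.
\end{equation}
\end{itemize}
\end{Theorem}

\begin{Remark}\label{re3.5}
The extra assumption in (ii) holds for all but a vanishing fraction of the
partitions of the given level. For $d=1$, statements of this type for the ordered
eigenvalues are known, see \cite{S5,LW,KRD}.
\end{Remark}

The estimates are uniform as $\vp\to0$, so we can pass to the Fourier transform
on $\R^d$. For $K>0$ let $\cT_K$ be the integral operator on
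$L^2(\{x\in\R^d: x_j>0,\ \sum_jx_j<1\})$ with kernel
$$\cT_K(x,x')=\frac1{(2\pi)^d}\int_{0<\theta_1<\dots<\theta_d<2\pi K}
e^{i(x'-x)\cdot\theta}\,d\theta .$$

\begin{Corollary}\label{co3.6}
For every partition $\mu$ with parts at most $d$, one can choose a real sequence
$v_1<v_2<\cdots$ with
\begin{equation}\label{3.4}
L\,p(v_k)+2\sum_{l\neq k}\arctan\frac1{v_k-v_l}=2\pi\mu_k,\qquad
L\sum_{k=1}^\infty p(v_k)=2\pi(K+|\mu|),
\end{equation}
in such a way that the eigenvalues of $\cT_K$, with multiplicities, are
\begin{equation}\label{3.5}
\lambda_\mu=\frac1{(2\pi)^d}\,\Res_{t=0}\ \frac1{t^{d+1}}
\prod_{k=1}^\infty\frac{v_k^2+\frac14}{(t-v_k)^2+\frac14}.
\end{equation}
They satisfy both parts of Theorem \ref{th3.4}.
\end{Corollary}

For $d=1$, the eigenvalues of the sine kernel are therefore
$\pi^{-1}\sum_kv_k/(v_k^2+\frac14)$. The sequences in Corollary \ref{co3.6} are
limits of solutions of \eqref{2.2}. We do not claim that the infinite system
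\eqref{3.4} has only one solution.

\section{Proof of Theorem \ref{th3.1}}\label{se4}

The proof has three steps. We first show that Derkachov's $Q$-operator commutes
with $T$. Next we show that it has simple spectrum, with eigenvectors $F_\mu$.
Finally, we compute $\lambda_\mu$ from one row of $T$. The last two steps rest on
the following identity, in which $(\alpha)_n$ is the Pochhammer symbol and
$\zeta_{IJ}=\prod_{k\in I,\,l\in J}\zeta_{kl}$.

\begin{Lemma}\label{le4.1}
For independent variables $w_1,\dots,w_n,\alpha,\beta$ we have
\begin{equation}\label{4.1}
\sum_{\sigma\in S_n}\prod_{k<l}\zeta_{\sigma(k)\sigma(l)}=n!
\end{equation}
and
\begin{equation}\label{4.2}
\sum_{I\sqcup J=\{1,\dots,n\}}\zeta_{IJ}\,(\alpha)_{|I|}(\beta)_{|J|}
\prod_{k\in I}(w_k-\beta)\prod_{l\in J}(w_l+\alpha)
=(\alpha+\beta)_n\prod_{k=1}^nw_k .
\end{equation}
\end{Lemma}

\begin{proof}
Both left-hand sides are symmetric in $w$, with at most simple poles on the
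diagonals, so they are polynomials. The first is bounded at infinity in each
variable. Hence it is constant, and dilating $w$ shows that it equals $n!$.

The second has degree at most one in each $w_k$, so it is a linear combination of
the elementary symmetric polynomials. Under the substitution $w_k=c+k-1$ these
become polynomials in $c$ of distinct degrees. It is therefore enough to check
\eqref{4.2} after this substitution. Then $\zeta_{IJ}$ vanishes unless
$I=\{1,\dots,m\}$ for some $m$, in which case it equals $\binom nm$. The
left-hand side becomes
\begin{align*}
&\sum_{m=0}^n\binom nm(\alpha)_m(\beta)_{n-m}(c-\beta)_m(c+\alpha+m)_{n-m}\\
&\qquad=(\beta)_n(c+\alpha)_n\ {}_3F_2(-n,\alpha,c-\beta;\,c+\alpha,1-\beta-n;\,1).
\end{align*}
The Pfaff-Saalsch\"utz formula \cite[Theorem 2.2.6]{AAR} evaluates this ${}_3F_2$
as $(c)_n(\alpha+\beta)_n/((c+\alpha)_n(\beta)_n)$, which gives the result.
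\end{proof}

In particular $\psi(0,\dots,0)=M!$, so $F_\mu\neq0$.

\subsection*{Commutation}
Extend the variables by $z_{j+L}=e^{i\vp}z_j$. For real $a$ define operators
$B_a^+$ and $B_a^-$ on $\cP$ by
\begin{equation}\label{4.3}
B_a^\pm\prod_{j=0}^dz_j^{n_j}=\prod_{j=0}^d\ \sum_{k+l=n_j}
\frac{(a)_k(1-a)_l}{k!\,l!}\,z_j^{\,l}z_{j\pm1}^k .
\end{equation}
For $0<a<1$, this means that $B_a^\pm F$ is obtained by replacing each $z_j$ by
$(1-\alpha_j)z_j+\alpha_jz_{j\pm1}$ and integrating each $\alpha_j$ over $[0,1]$
against the density $\pi^{-1}\sin(\pi a)\,\alpha^{a-1}(1-\alpha)^{-a}$. Apart from
the twist $e^{i\vp}$, this is the operator of \cite{De} for spin $1/2$.

The coefficient of $z^{n'}$ in $B_a^+z^n$ is the sum of
$$e^{i\vp k_d}\prod_j\frac{(a)_{k_j}(1-a)_{l_j}}{k_j!\,l_j!}$$
over the nonnegative solutions of $l_j+k_j=n_j$ and $l_j+k_{j-1}=n_j'$, with
indices modulo $L$. The coefficient of $z^n$ in $B_a^-z^{n'}$ is the complex
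conjugate sum. Thus
\begin{equation}\label{4.4}
(B_a^+)^*=B_a^- .
\end{equation}

We claim that the two operators are also adjoint for the form \eqref{2.1}. Let
$0<a<1$, $s(x)=2\sin(x/2)$ and $\theta<\theta'<\theta+2\pi$. If
$e^{i\eta}=(1-\alpha)e^{i\theta}+\alpha e^{i\theta'}$ with $\theta<\eta<\theta'$,
then
$$\alpha=e^{i(\eta-\theta')/2}\frac{s(\eta-\theta)}{s(\theta'-\theta)},\qquad
1-\alpha=e^{i(\eta-\theta)/2}\frac{s(\theta'-\eta)}{s(\theta'-\theta)} .$$
So $\alpha$ runs from $0$ to $1$ in the lower half-plane, and along this path
\begin{equation}\label{4.5}
\alpha^{a-1}(1-\alpha)^{-a}d\alpha=
e^{i(\eta-(1-a)\theta-a\theta')/2}\,s(\eta-\theta)^{a-1}s(\theta'-\eta)^{-a}\,d\eta .
\end{equation}
By Cauchy's theorem we may use this path in place of $[0,1]$.

Let $\Omega$ be the set of increasing real sequences $(\theta_j)_{j\in\Z}$ with
$\theta_{j+L}=\theta_j+\vp$, and put $z_j=e^{i\theta_j}$. By homogeneity,
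\eqref{2.1} is $(2\pi)^{-L}$ times the integral of $F\overline G$ over $\Omega$
modulo the simultaneous translation by $2\pi$. Formula \eqref{4.5} shows that for
$\theta\in\Omega$
$$B_a^+F(\theta)=\int\kappa(\theta,\eta)F(\eta)\,d\eta_0\cdots d\eta_d .$$
The integral is over all $\eta\in\Omega$ that interlace with $\theta$, that is,
$\theta_j<\eta_j<\theta_{j+1}$ for all $j$, and
$$\kappa(\theta,\eta)=\Big(\frac{\sin\pi a}{\pi}\Big)^Le^{-ia\vp/2}
\prod_{j=0}^de^{i(\eta_j-\theta_j)/2}\,
s(\eta_j-\theta_j)^{a-1}s(\theta_{j+1}-\eta_j)^{-a}.$$
For $B_a^-$ we apply \eqref{4.5} to the arcs $(\eta_{j-1},\eta_j)$, with $1-a$ in
place of $a$. This gives
$$B_a^-G(\eta)=\int\overline{\kappa(\theta,\eta)}\,G(\theta)\,
d\theta_0\cdots d\theta_d,$$
under the same interlacing condition. The kernel is absolutely integrable, so
Fubini's theorem yields
$\langle TB_a^+F,G\rangle=\langle TF,B_a^-G\rangle$. Together with \eqref{4.4} and
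$T^*=T$, this proves that $T$ commutes with $B_a^+$ and $B_a^-$.

The integral \eqref{2.1}, taken in $\R^d$, defines $T(\Phi)$ for every $\Phi>0$.
Its entries are analytic in $\Phi$, while those of $B_a^\pm$ are polynomials in
$e^{\pm i\vp}$. By analytic continuation,
\begin{equation}\label{4.6}
[T(\vp+2\pi m),B_a^-]=0\qquad\text{for }m=0,1,2,\dots
\end{equation}

\subsection*{Eigenvectors}
We show that
\begin{equation}\label{4.7}
B_a^-F_\mu=\prod_{k=1}^M\frac{w_k+a}{w_k}\ F_\mu .
\end{equation}
Take $0\leq x_1\leq\dots\leq x_M\leq d$ and split $x$ into maximal blocks of equal
entries. By \eqref{4.4}, the coefficient of $z_{x_1}\cdots z_{x_M}$ in
$B_a^-F_\mu$ is $\langle F_\mu,B_a^+z_{x_1}\cdots z_{x_M}\rangle$. This is a
weighted sum of values of $\psi$. In each block, say of size $n$, we increase the
last $k$ entries by one, with weight $(a)_k(1-a)_{n-k}/(k!(n-k)!)$. By
\eqref{2.7}, this description remains correct when some entries become equal to
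$L$.

Group the permutations in \eqref{2.6} by the sets of indices that they assign to
the blocks. The factors $\zeta$ linking different blocks depend only on these
sets. By \eqref{4.1}, a block of size $n$ with entries $j$ and index set $D$
contributes $n!\prod_D\xi_k^j$ to $\psi(x)$. In the weighted sum it contributes
$$\prod_{k\in D}\xi_k^j\sum_{I\sqcup J=D}\zeta_{IJ}\,(1-a)_{|I|}(a)_{|J|}
\prod_{l\in J}\frac{w_l+1}{w_l}
=n!\prod_{k\in D}\xi_k^j\,\frac{w_k+a}{w_k}.$$
Here we used \eqref{4.2} with $\alpha=1-a$, $\beta=a$ and $w_k+a$ in place of
$w_k$. This proves \eqref{4.7}.

As a polynomial in $a$, the eigenvalue in \eqref{4.7} determines $\mu$. Hence for
all but finitely many $a\in(0,1)$, the operator $B_a^-$ has $\dim\cP$ distinct
eigenvalues. It follows that the $F_\mu$ form a basis, and by \eqref{4.6} they are
eigenvectors of every $T(\vp+2\pi m)$. The shift $B_1^+$ is the inverse of
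$B_1^-$, and $B_a^+=B_1^+B_{1-a}^-$. So $B_a^+$ is diagonal in the same basis.
Thus $B_a^-$ is normal, and the basis is orthogonal.

\subsection*{Eigenvalues}
Let $\Phi=\vp+2\pi m$ and let $\lambda(\Phi)$ be the eigenvalue of $T(\Phi)$ on
$F_\mu$. Pairing with $z_0^M$ gives
$$(2\pi)^dM!\,\lambda(\Phi)=\int_{0<\theta_1<\dots<\theta_d<\Phi}
F_\mu(\theta)\,d\theta .$$
Put $\theta_0=0$, $\theta_L=\Phi$ and $N_j=\#\{k:x_k>j\}$. Then
$z_{x_1}\cdots z_{x_M}=\prod_{j=0}^de^{iN_j(\theta_{j+1}-\theta_j)}$. The integral
of this monomial is a convolution of $L$ exponentials, so it is the sum of the
residues of $e^{\Phi t}/\prod_j(t-iN_j)$. Moving each pole $t=ik$ to the origin,
we obtain
\begin{equation}\label{4.8}
(2\pi)^dM!\,\lambda(\Phi)=\Res_{t=0}\ e^{\Phi t}\sum_x\
\sum_{k\in\{N_0,\dots,N_d\}}
\frac{e^{i\vp k}\psi(x)}{\prod_{j=0}^d\big(t-i(N_j-k)\big)} .
\end{equation}

We now unfold this sum to the line. For a weakly increasing $y\in\Z^M$, let
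$n_j(y)=\#\{l:y_l>j\}$ for $j\geq0$ and $n_j(y)=-\#\{l:y_l\leq j\}$ for $j<0$.
Define
$$W(y)=\prod_{j\in\Z}\frac{t}{t-in_j(y)} .$$
The order of vanishing of $W(y)$ at $t=0$ is the diameter of the set
$\{0,y_1,\dots,y_M\}$. To a pair $(x,k)$ in \eqref{4.8} we attach
$$y=(x_{M-k+1}-L,\dots,x_M-L,x_1,\dots,x_{M-k}).$$
If $N_{j_0}=k$, then the entries of $y$ lie in $[j_0-d,j_0]$, and $N_j-k$ equals
$n_j(y)$ for $j\leq j_0$ and $n_{j-L}(y)$ for $j>j_0$. Also
$\psi(y)=e^{i\vp k}\psi(x)$ by \eqref{2.7}. So the corresponding term of the
double sum is $t^{-L}\psi(y)W(y)$.

Every $y$ for which the above diameter is at most $d$ arises exactly once: $k$ is
the number of negative entries, and $x$ is recovered by adding $L$ to them. For
all other $y$ we have $W(y)=O(t^L)$. Therefore
\begin{equation}\label{4.9}
(2\pi)^dM!\,\lambda(\Phi)=\Res_{t=0}\ \frac{e^{\Phi t}}{t^L}
\sum_{y_1\leq\dots\leq y_M}\psi(y)W(y),
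\end{equation}
where the sum is a formal power series in $t$.

To evaluate it, put $u=it$, so that $W(y)=\prod_ju/(u+n_j(y))$. For a set $D$ of
$n$ indices, let $\psi_D$ be the function \eqref{2.6} formed with the variables
$w_k$, $k\in D$. Let $X_D$, $Y_D$ and $Z_D$ be the sums of $\psi_D(y)W(y)$ over
the weakly increasing $y\in\Z^n$ with positive, nonnegative and negative entries,
respectively. They equal $1$ if $D$ is empty. For a concatenation $y=(y',y'')$ we
have
$$\psi_D(y)=\sum\zeta_{IJ}\,\psi_I(y')\psi_J(y''),$$
summed over the decompositions $D=I\sqcup J$ of the matching sizes. Moreover
$W(y)=W(y')W(y'')$ if $y'\leq0\leq y''$. Shifting all entries by one, and
splitting off the zero entries, we get for $n\geq1$
$$X_D=\frac{u}{u+n}\,Y_D\prod_{k\in D}\xi_k,\qquad
Y_D=\sum_{I\sqcup J=D}\zeta_{IJ}\,|I|!\,X_J .$$
Since $u/(u+n)=O(u)$, these relations determine $X_D$ and $Y_D$ by induction on
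$n$. By \eqref{4.2} with $\alpha=1$ and $\beta=u$, their solution is
$$X_D=(u)_n\prod_{k\in D}\frac{w_k+1}{w_k-u},\qquad
Y_D=(u+1)_n\prod_{k\in D}\frac{w_k}{w_k-u}.$$
The substitution $y\to(-y_n,\dots,-y_1)$, $w_k\to-1-w_k$, $u\to-u$ preserves
$\psi_D(y)W(y)$. Hence
$$Z_D=(-u)_n\prod_{k\in D}\frac{w_k}{w_k+1-u}.$$
The sum in \eqref{4.9} equals $\sum_{I\sqcup J}\zeta_{IJ}Z_IY_J$. Applying
\eqref{4.2} with $\alpha=-u$, $\beta=u+1$ and $w_k+1$ in place of $w_k$, we find
that it is
$$M!\prod_{k=1}^M\frac{w_k(w_k+1)}{(w_k-u)(w_k+1-u)}=M!\,R_\mu(t).$$
Consequently
\begin{equation}\label{4.10}
\lambda(\vp+2\pi m)=\frac1{(2\pi)^d}\,\Res_{t=0}\
\frac{e^{(\vp+2\pi m)t}R_\mu(t)}{t^L},
\end{equation}
and the case $m=0$ is \eqref{3.1}. \qed

\section{Proof of Theorem \ref{th3.3}}\label{se5}

We express $P_\mu$ as a periodic sum and count the sign changes of this sum on a
horizontal line. The sum is analogous to the Hill determinant of the periodic
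Toda chain \cite{PG}.

Let $f(t)=e^{\vp t}t^{-L}R_\mu(t)$. We first show that
\begin{equation}\label{5.1}
\sum_{n\in\Z}f(t+in)=(2\pi)^L\frac{P_\mu(y)}{(1-y)^L},\qquad y=e^{-2\pi t}.
\end{equation}
If a point of the torus has $r$ descents, then the $L$ consecutive differences of
$(0,\theta_1,\dots,\theta_d,\vp)$, reduced to $[0,2\pi)$, add up to $\vp+2\pi r$.
Almost every such point therefore has $\binom{m-r+d}{d}$ lifts to the simplex of
size $\vp+2\pi m$ if $m\geq r$, and none otherwise. Thus for $|y|<1$
\begin{equation}\label{5.2}
\sum_{m\geq0}\lambda(\vp+2\pi m)\,y^m=\frac{P_\mu(y)}{(1-y)^L}.
\end{equation}
Take a generic $t$ with $\Re t>0$ and consider the function
$2\pi f(z)/(1-ye^{2\pi z})$. Since $0<\vp<2\pi$, it is $O(|z|^{-2})$ on large
circles that keep away from its poles, so its residues add up to zero. The
residues at $v_k+i/2$ and $v_k-i/2$ cancel by \eqref{2.5}. The residue at $t+in$
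is $-f(t+in)$. By \eqref{4.10}, the residue at $0$ is $(2\pi)^L$ times
\eqref{5.2}. This proves \eqref{5.1}, for all $t$ by analytic continuation.

For real $x$, an argument of $e^{-i\vp/2}(x+i/2)^LQ(x+i)$ is
\begin{equation}\label{5.3}
\Theta(x)=\frac L2\,p(x)+\sum_{l=1}^M\arg(x-v_l+i)-\frac\vp2 .
\end{equation}
It has negative derivative and decreases from $\pi(M+L)-\vp/2$ to $-\vp/2$. By
\eqref{2.2},
\begin{equation}\label{5.4}
\Theta(v_k)=\pi\big(\mu_k+M-k+\tfrac12\big).
\end{equation}
The complement of the numbers $\mu_k+M-k$ in $\{0,\dots,M+d-1\}$ consists of the
numbers $M-1+j-\mu_j'$ for $j=1,\dots,d$, see \cite[I.(1.7)]{M}. We define the
\emph{holes} $h_1>\dots>h_d$ by
$$\Theta(h_j)=\pi\big(M+j-\mu_j'-\tfrac12\big).$$
Exactly $\mu_j'$ of the $v_k$ lie to the left of $h_j$.

Now write
$$\sum_{n\geq0}f(x+i/2+in)=f(x+i/2)H(x),\qquad
H(x)=1+\sum_{n\geq1}e^{i\vp n}\prod_b\frac{b}{b+n}.$$
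Here $b$ runs over the number $\frac12-ix$, repeated $L$ times, and the numbers
$-i(x-v_k)$ and $1-i(x-v_k)$. All of them have $\Re b\geq0$. The function $H$ is
continuous on $\R$, and $H(v_k)=1$. We claim that
\begin{equation}\label{5.5}
\Re H(x)\geq\tfrac12 .
\end{equation}
This is an instance of the subordination theorem of Hallenbeck and Ruscheweyh
\cite{HR}, and we include the argument. Suppose that $g(z)=\sum c_nz^n$ satisfies
$\Re g\geq\frac12$ in the unit disc, and that $\Re b\geq0$, $b\neq0$. Put
$\tilde g(z)=\sum c_nz^nb/(b+n)$, so that $g=\tilde g+z\tilde g'/b$. At a point of
the circle $|z|=r<1$ where $\Re\tilde g$ is smallest, $z\tilde g'$ is real and
nonpositive. There we have $\Re\tilde g\geq\Re g\geq\frac12$. Hence
$\Re\tilde g\geq\frac12$ in the whole disc. Starting from $g=1/(1-z)$, applying
this once for each $b$ and letting $z\to e^{i\vp}$ gives \eqref{5.5}.

Put $\tilde\Theta=\Theta-\arg H$, with $|\arg H|<\pi/2$. At $t=x+i/2$, the terms
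of \eqref{5.1} with $n<0$ are the conjugates of those with $n\geq0$. Also
$Q(x)f(x+i/2)$ is a positive multiple of $e^{-i\Theta(x)}$. So for $x\neq v_k$,
the number $Q(x)P_\mu(-e^{-2\pi x})$ is a positive multiple of
$\cos\tilde\Theta(x)$.

The continuous function $\tilde\Theta$ agrees with $\Theta$ at every $v_k$. It is
less than $\pi/2$ near $+\infty$ and greater than $\pi(M+d-\frac12)$ near
$-\infty$. By the intermediate value theorem there are
$\delta_1>\dots>\delta_d$ such that $\tilde\Theta(\delta_j)=\Theta(h_j)$, with
$\delta_j$ in the same component of $\R\setminus\{v_1,\dots,v_M\}$ as $h_j$. Thus
$P_\mu$ vanishes at the $d$ points $-e^{-2\pi\delta_j}$. Since
$\deg P_\mu\leq d$, $P_\mu(1)=1$ and $P_\mu(0)=\lambda_\mu$, we obtain
\eqref{3.2}. \qed

\section{Proofs of Theorem \ref{th3.4} and Corollary \ref{co3.6}}\label{se6}

In view of \eqref{3.2}, we have to locate $\delta_1$. A sum rule counts the
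particles between $\delta_1$ and $0$, and Baxter's equation gives their density.
Let $N(x)=\#\{k:v_k<x\}$, and choose $Y\in\frac12+\Z$ with
$K+\nu+2\leq Y<K+\nu+3$. The constants $c,C>0$ below depend only on $d$.

Adding equations \eqref{2.2} gives
\begin{equation}\label{6.1}
\frac1{2\pi}\sum_kp(v_k)=\frac{K+|\mu|}{L}=N(\delta_1)+\frac{K-\nu}{L}.
\end{equation}
Comparing the coefficients of $t^{1-L}$ in \eqref{5.1} gives
$$2\sum_k\frac{v_k}{v_k^2+\frac14}=\pi L-\vp-2\pi P_\mu'(1),$$
which is bounded because $0\leq P_\mu'(1)\leq d$. The function
$$\omega(v)=\frac1{2\pi}\Big(p(v)-\frac{v}{v^2+\frac14}\Big)-\mathbf 1_{v<0}$$
is $O((1+|v|)^{-3})$, and it is odd and continuous away from $0$. Combining these
formulas, we get
\begin{equation}\label{6.2}
\frac{K-\nu}{L}=N(0)-N(\delta_1)+\sum_k\omega(v_k)+O(1).
\end{equation}

On the real line, the right-hand side of \eqref{2.5} is a positive multiple of
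$\cos\Theta$. Hence
$$\Lambda(z)=(Az+B)\prod_{j=1}^d(z-h_j)$$
with real $A$ and $B$. Let $U(z)=\log|Q(z+i)/Q(z)|$. For $\Im z\geq\frac12$ we
have $|Q(z-i)|\leq|Q(z)|$ and $|z-i/2|\leq|z+i/2|$. So \eqref{2.5} implies
\begin{equation}\label{6.3}
\Big|\,e^{U(z)}-\frac{|\Lambda(z)|}{|z+i/2|^L}\Big|\leq1,
\qquad\Im z\geq\tfrac12 .
\end{equation}
Note that
\begin{equation}\label{6.4}
U(x+i/2)=\sum_k\gamma(x-v_k),\qquad
\gamma(x)=\frac12\log\frac{x^2+\frac94}{x^2+\frac14}.
\end{equation}

\begin{Lemma}\label{le6.1}
We have $|A|\leq2$ and
\begin{equation}\label{6.5}
B\geq\frac{2M}{L}\sin\frac\vp2,\qquad
(|A|Y+B)\prod_{j=1}^d(Y+|h_j|)\leq CY^L .
\end{equation}
Every interval of length one contains at most $C\log Y$ of the points $v_k$.
\end{Lemma}

\begin{proof}
Expanding \eqref{2.5} at infinity gives $A=2\cos(\vp/2)$ and
$$B-A\sum_jh_j=(2M+L)\sin(\vp/2).$$
Consider the interval on which $0\leq\Theta\leq\pi(M+d)$. There the zeros of
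$\cos\Theta$ are simple, and they are exactly the $v_k$ and the $h_j$. So $Az+B$
has no zero in this interval. It is positive at the right endpoint, where
$\Theta=0$. Thus $-Ah_j<B$ for all $j$, and the first inequality in \eqref{6.5}
follows.

For $\Im z>0$ let $\Xi(z)=\sum_k(\pi-\arg(z-v_k))$. The function
$\Xi(z+i)-\Xi(z)$ is bounded and harmonic, with boundary values
$$\pi(M-N(x))-\Theta(x)+\tfrac12Lp(x)-\tfrac12\vp .$$
By \eqref{5.4} and the monotonicity of $\Theta$, they are at most $3\pi L$ in
absolute value. The same bound then holds in the half-plane. By \eqref{6.1} and
$|\mu|\leq d\nu$, we have $\Xi(i/2)=\frac12\sum_kp(v_k)\leq\pi Y$. Therefore
$\Xi(iY)\leq CY$. With $\vartheta_k=\pi-\arg(iY-v_k)$ we obtain
$$U(iY)\leq\sum_k\frac{2Y}{Y^2+v_k^2}=\frac2Y\sum_k\sin^2\vartheta_k
\leq\frac2Y\,\Xi(iY)\leq C .$$
Now \eqref{6.3} gives $|\Lambda(iY)|\leq CY^L$, which yields the second inequality
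in \eqref{6.5}.

That inequality implies $|\Lambda(z)|\leq C(Y+|z|)^L$ for all $z$. By \eqref{6.3},
$U(x+i/2)\leq C\log Y$ for all real $x$. The last assertion follows from
\eqref{6.4}, since $\gamma$ is positive and continuous.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th3.4}]
By Lemma \ref{le6.1} and \eqref{6.2},
\begin{equation}\label{6.6}
\Big|N(0)-N(\delta_1)-\frac{K-\nu}{L}\Big|\leq C\log Y .
\end{equation}
The lemma also gives $|N(0)-N(\delta_1)|\leq C(1+|\delta_1|)\log Y$. If
$|\nu-K|/\log Y$ exceeds a suitable constant, it follows that $\delta_1$ has the
sign of $\nu-K$ and that $|\delta_1|\geq c|\nu-K|/\log Y$. Then (i) follows from
the inequalities
$$\lambda_\mu\leq e^{-2\pi\delta_1},\qquad 1-\lambda_\mu\leq d\,e^{2\pi\delta_1},$$
which are consequences of \eqref{3.2}. In the remaining case (i) is trivial for
$C$ large.

We turn to (ii), where $Y\asymp K$. It suffices to prove \eqref{3.3} along a
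subsequence of any given sequence. By \eqref{6.6},
\begin{equation}\label{6.7}
N(0)-N(\delta_1)=N(0)-N(h_1)=O(\log K).
\end{equation}
For $j\geq2$ we have $N(\delta_j)=N(h_j)\leq\mu_2'$, and
$\mu_1'-\mu_2'=K^{1-o(1)}$ by assumption. Lemma \ref{le6.1} therefore shows that
\begin{equation}\label{6.8}
\delta_j\leq-K^{1-o(1)},\qquad h_j\leq-K^{1-o(1)},\qquad j\geq2 .
\end{equation}
Since $\vp$ stays away from $2\pi$, the ratio $B/K$ is bounded below by
\eqref{6.5}. Hence for each fixed $x$
$$|\Lambda(x+i/2)|\asymp B\,(1+|h_1|)\prod_{j\geq2}|h_j| .$$
By \eqref{6.5} and \eqref{6.8}, along a subsequence the right-hand side is
$K^{q+o(1)}$ with $d\leq q\leq L$, and $q=d$ if $h_1$ is bounded.

The measures $\rho=dN/\log K$ have uniformly bounded mass on unit intervals. So we
may assume that they converge vaguely to a measure $\rho_\infty$. By \eqref{6.3}
and \eqref{6.4}, $\gamma*\rho_\infty$ is identically equal to $q$. The Fourier
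transform of $\gamma$ is $\pi(e^{-|k|/2}-e^{-3|k|/2})/|k|$. It never vanishes, and
it equals $\pi$ at $k=0$. Wiener's Tauberian theorem now gives
$\rho_\infty=(q/\pi)\,dx$.

Combined with \eqref{6.7}, this shows that $\delta_1$ and $h_1$ are bounded. Thus
$q=d$, and we may assume that $\delta_1\to\delta$. Divide \eqref{6.2} by $\log K$.
Since $\int\omega=0$, we obtain $-b/L=-d\delta/\pi$, that is,
$\delta=\pi b/(dL)$. Substituting this and \eqref{6.8} in \eqref{3.2} proves
\eqref{3.3}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{co3.6}]
Fix $K$, put $\vp=2\pi K/M$ and let $M\to\infty$. Passing to a subsequence, we may
assume that for every $\mu$ and $k$ the point $v_k$ has a limit in
$[-\infty,\infty]$. Fix $\mu$. Adding equations \eqref{2.2} for $k>n$ gives
\begin{equation}\label{6.9}
L\sum_{k>n}p(v_k)+2\sum_{l\leq n<k}\arctan\frac1{v_k-v_l}
=(M-n)\vp+2\pi\sum_{k>n}\mu_k .
\end{equation}
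All terms on the left are positive, and the right-hand side is at most
$C_0=2\pi(K+|\mu|)$. The case $n=0$ shows that $p(v_k)\leq C_0/k$. Hence
$v_k\geq1$ for $k>n_0$, with $n_0$ independent of $M$. For $k>l>n_0$ we have
$2\arctan(1/(v_k-v_l))\geq p(v_k)$. So \eqref{6.9} yields the uniform tail bound
\begin{equation}\label{6.10}
\sum_{k>n}\frac1{v_k}\leq2\sum_{k>n}p(v_k)\leq\frac{2C_0}{n-n_0},\qquad n>n_0 .
\end{equation}

Suppose that $v_k\to+\infty$ exactly for $k>n$. By \eqref{6.10}, the left-hand side
of \eqref{6.9} tends to $0$, while the right-hand side has a limit of at least
$2\pi K$. This is impossible. Suppose next that $v_k\to-\infty$ exactly for
$k\leq n$, where $n\geq1$, and add the first $n$ equations \eqref{2.2}. The
left-hand side tends to $2\pi Ln$, while the right-hand side is at most
$2\pi dn+o(1)$. This is also impossible, so all the limits are finite.

They are distinct, because $\Theta(v_k)-\Theta(v_{k+1})\geq\pi$ and $\Theta'$ is
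bounded uniformly in $M$ by Lemma \ref{le6.1}. By \eqref{6.10} we can pass to the
limit in \eqref{2.2}, \eqref{6.1} and \eqref{3.1}. This gives \eqref{3.4} and shows
that $\lambda_\mu$ converges to the number \eqref{3.5}. That number is positive by
\eqref{3.2}, since $\delta_1<v_{\mu_1'+1}$.

The matrix entries of $T$ are $M^{-d}\,\cT_K(n/M,n'/M)$. The corresponding step
kernels converge to the kernel of $\cT_K$ in the Hilbert-Schmidt norm. Hence the
positive eigenvalues converge, with multiplicities. By Theorem \ref{th3.4}(i), for
each $\varepsilon>0$ the partitions with $\lambda_\mu>\varepsilon$ belong to a
finite set independent of $M$. So \eqref{3.5} lists all positive eigenvalues of
$\cT_K$. Zero is not an eigenvalue, because the Fourier transform of a compactly
supported function is analytic.

Part (i) of Theorem \ref{th3.4} passes to the limit directly. For part (ii), given
a sequence of pairs $(K,\mu)$, choose for each of them $M\geq2K$ so that the
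discrete eigenvalue differs from \eqref{3.5} by less than $1/K$.
\end{proof}

\begin{Remark}
In the language of spin chains, $\Lambda(z)$ is an eigenvalue of the transfer
matrix, see \cite{De}. The coefficients of the transfer matrix are difference
operators on the lattice simplex, and they take the place of Slepian's tridiagonal
matrix, although we did not need them. Lemma \ref{le4.1} rests on a summation
formula that has a $q$-analog. It is natural to ask whether, for $q$ a root of
unity, the same method diagonalizes time-band limiting for two lattice simplices
in $(\Z/N\Z)^d$. This would extend \cite{BCV} to several variables, with
trigonometric Ruijsenaars-Schneider equilibria in place of the rational ones.
\end{Remark}

\end{document}
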